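# Algebraic isomonodromic deformations with rank one residues

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study, in every rank, the finite braid group orbits of irreducible local systems on the punctured sphere whose monodromies at the finite punctures are pseudo-reflections. Up to middle convolution, and outside finitely many algebraic families, such a local system either has finite monodromy or is the direct image of a rank one local system under a rational function. When the number of punctures exceeds an absolute constant, there is no exception.

## 1. Introduction

We first state our result, which describes the algebraic isomonodromic deformations of arbitrary rank whose residues at the finite poles have rank one. We then relate it to the known examples and classifications.

### 1.1. Braid orbits of pseudo-reflections

A local system on $\mathbb C\setminus\{x_1,\dots,x_n\}$ is a tuple $(R_1,\dots,R_n)$ in $GL(V)$, up to conjugacy. The braid group acts by the moves $(R_i,R_{i+1})\mapsto(R_iR_{i+1}R_i^{-1},R_i)$. The monodromy of an algebraic isomonodromic deformation has finite orbit.

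**Definition 1.1.** A *reflection tuple* is an irreducible tuple, of length $n\ge2$, in which every $R_i-1$ has rank one.

Transvections and elements of infinite order are allowed, and nothing is assumed about $\dim V$ or the monodromy at infinity. Every non-scalar element of $GL_2(\mathbb C)$ is a multiple of a pseudo-reflection, so this class covers the irreducible monodromy of Garnier systems.

Katz's middle convolutions $MC_\lambda$, $\lambda\in\mathbb C^*$, preserve the class and commute with braids, while changing the rank (see 2.1).

**Definition 1.2.** A reflection tuple is *standard* if one of its middle convolutions is of one of the following two kinds.

1. It generates a finite group.
2. It is the monodromy of $\varphi_*\chi$. Here $\varphi:\mathbb P^1\to\mathbb P^1$ is a rational function whose finite critical values are simple and lie among the $x_i$. The rank one local system $\chi$ is singular only at the poles of $\varphi$ and at one preimage of each remaining $x_i$.

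Standard tuples have finite orbit. Indeed, in the second case there are finitely many coverings with given branch points, and $\chi$ is determined by its local monodromies. Up to a rank one twist, Girand's two-parameter family [Gi] is the case $n=4$, $\deg\varphi=2$.

### 1.2. Main results

**Theorem A.** *There is an absolute constant $n_0$ such that a reflection tuple of length $n\ge n_0$, of any rank, has finite braid orbit if and only if it is standard.*

**Theorem B.** *There is an absolute constant $N_1$ such that a reflection tuple of any length and rank is standard as soon as its braid orbit is finite with more than $N_1$ elements.*

Having at most $N_1$ points in the orbit is a constructible condition. So the non-standard finite orbits, **for all lengths and ranks together**, lie in finitely many algebraic families of finite orbits. We do not list these families, and the constants given by the proof are very large.

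**Remark 1.3.** Exceptions exist. The six-punctured family of [BM, Theorem B] gives tuples with $n=5$ and $\det R_i=t$. Take $t$ transcendental. In the notation of 2.1, the product has eigenvalues $1,1,1,\pm t^2,\pm t^3$ on $\mathbb C^5$, so no convolution is finite. A monomial convolution would consist of five transpositions. These eigenvalues would force their product to induce the trivial permutation, which is impossible.

### 1.3. Isomonodromic deformations

A rank one residue with non-integral trace has a pseudo-reflection as local monodromy. We therefore obtain the following.

**Corollary C.** *Consider an algebraic solution of the Schlesinger equations with irreducible monodromy, whose residues at the finite poles have rank one and non-integral trace. Its monodromy is standard or belongs to one of finitely many algebraic families. It is always standard if there are at least $n_0$ finite poles.*

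For the passage from finite orbits back to algebraic deformations, see [Co].

The case $n=3$ is Painlevé VI. It was classified by Lisovyy and Tykhyy [LT], and Boalch [Bo] related it to reflections. Rank two was settled by Tykhyy [Ty], Lam–Landesman–Litt [LLL] and Bronstein–Maret [BM]. Euclidean reflections were treated by Dubrovin–Mazzocco [DM] and Michel [Mi]. Recent work in higher rank concerns fixed points in $PU(2,1)$ [BLM] and KZ-type equations [Ne].

Lam, Landesman and Litt ask how far middle convolution accounts for finite orbits in higher rank. Theorems A and B answer this for pseudo-reflections.

Our proof uses [LT], the affine classification of Cousin–Moussard [CM], and a bound of Beukers–Smyth [BS]. Ramsey's theorem produces a large regular sub-tuple, which then constrains all the other entries. Restriction to sub-spheres and Dehn twists are used as in [BM, Mi]. Conjugating a block with trivial product is the trick of Conway and Parker [FV]. Working with a large star is reminiscent of [CGSS].

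## 2. Cartan matrices

### 2.1. Middle convolution

Write $R_i=1-v_i\otimes\alpha_i$, with *root* $v_i$ and *coroot* $\alpha_i$, and set
$$c_{ij}=\alpha_i(v_j),\qquad t_i=1-c_{ii}=\det R_i,\qquad \kappa_{ij}=\kappa(R_i,R_j)=c_{ij}c_{ji}.$$
The *Cartan matrix* $C=(c_{ij})$ is defined up to *gauge*, that is, conjugation by diagonal matrices. Conversely, $C$ defines operators $R_i$ on the space $\mathbb C^n$ with basis $(v_i)$.

Draw an arrow $i\to j$ when $c_{ij}\neq0$. Reflection tuples up to conjugacy correspond to strongly connected Cartan matrices up to gauge, with $V=\mathbb C^n/\ker C$.

Let $C^\lambda$ have entries $c_{ij}$ for $i<j$, $\lambda c_{ij}$ for $i>j$, and $1-\lambda t_i$ on the diagonal. Then $MC_\lambda$ is the tuple on $V_\lambda=\mathbb C^n/\ker C^\lambda$ (see [DR, Bo]). Let $G_\lambda$ be the group it generates, and put $G=G_1$. As $(C^\lambda)^\mu=C^{\lambda\mu}$, we may normalise any chosen $\lambda$ to $1$.

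If $U$ is the strictly upper triangular part of $C$ and $g=R_1\cdots R_n$ acts on $\mathbb C^n$, then
$$C^\lambda=(1+U)(1-\lambda g).\tag{1}$$
For a set $I$ of indices we put $D_I(\lambda)=\det C_I^\lambda$, where $C_I$ is the principal submatrix.

A move replaces $v_{i+1}$ by $v_{i+1}-c_{i,i+1}v_i$ and $\alpha_{i+1}$ by $\alpha_{i+1}+t_i^{-1}c_{i+1,i}\alpha_i$, and then exchanges the two indices. These coefficients do not depend on $\lambda$, and one checks at once that moves commute with $C\mapsto C^\lambda$.

### 2.2. Braid moves

*From now on we fix a reflection tuple with finite orbit.* A *position* is a tuple obtained from it by moves. A *sub-tuple* is a subsequence of a position.

When two neighbours cross, we may keep either one unchanged and conjugate the other. So any subsequence can be brought unchanged to the front. In particular, the Cartan matrix of a sub-tuple has finite orbit up to gauge. The words "bounded" and "large" refer to absolute constants, except in Section 5.

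**Lemma 2.1.** *Let $I$ be a set of consecutive entries of a sub-tuple, connected when orientations are ignored, and let $j$ be another entry. Let $g$ be the product of the entries of $I$, acting on $\mathbb C^I$. Put $\beta=\alpha_j|_{\mathbb C^I}$ and $w=gv_j-v_j\in\mathbb C^I$.*

*Choose $N\ge1$ such that the $N$-th power of the full twist on $I$ fixes $C_{I\cup\{j\}}$ up to gauge. Then*
$$\beta g^N=\theta\beta,\qquad g^Nw=\theta w$$
*for some $\theta\in\mathbb C^*$. In particular, the roots of $D_I$ that are not roots of $D_{I\cup\{j\}}$ differ by roots of unity.*

*Proof.* The full twist replaces $v_i,\alpha_i$ by $gv_i,\alpha_ig^{-1}$ for $i\in I$, and it fixes $C_I$. The gauge transformation is therefore scalar on $I$. Row $j$ gives the first equality. Column $j$ gives the second, since the coordinates of $w$ are $-(1+U)^{-1}$ times that column.

If $C_I^\lambda\xi=0$ with $\xi\ne0$, then $g\xi=\lambda^{-1}\xi$ by (1). Either $\beta(\xi)=0$, and then $D_{I\cup\{j\}}(\lambda)=0$, or $\lambda^{-N}=\theta$. ∎

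**Lemma 2.2.** *Let $\alpha$ be a covector and $v$ a vector. Suppose that $\alpha(v_{k_1})\,c_{k_1k_2}\cdots c_{k_{m-1}k_m}\,\alpha_{k_m}(v)\ne0$ for some entries of a block. After moves inside the block, this holds with $m=1$.*

*Proof.* Take $m$ minimal and suppose $m\ge2$. Then $\alpha(v_{k_2})=0$, and $\alpha_{k_1}$ kills $v_{k_3},\dots,v_{k_m},v$.

Move $R_{k_1}$ until it has crossed $R_{k_2}$, conjugating the entries it crosses. The root $v_{k_2}$ changes by a nonzero multiple of $v_{k_1}$, and the later roots of the chain are unchanged. The coroots change by multiples of $\alpha_{k_1}$. So $k_2,\dots,k_m$ is a shorter chain. ∎

A block with product $1$ crosses its neighbours without changing them. It can therefore be conjugated by any word in the other entries, with these staying fixed.

**Lemma 2.3.** *Suppose a block of a sub-tuple has product $1$ on $V$. Let $I$ be a strongly connected set of at least two other entries, such that $\beta=\alpha_j|_{\mathbb C^I}\ne0$ for some $j$ in the block. Then the irreducible group defined by $C_I$ is virtually abelian.*

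*Proof.* Conjugating the block by $h\in\langle R_i:i\in I\rangle$ replaces $\beta$ by $\beta h^{-1}$. So the line $\mathbb C\beta$ has finite orbit, and a subgroup of finite index acts diagonally on the span of this orbit. Since $\beta R_i-\beta=-\beta(v_i)\alpha_i$, connectedness shows that this span contains all $\alpha_i$, $i\in I$. These span the dual of $\mathbb C^I/\ker C_I$. ∎

### 2.3. Two general facts

**Lemma 2.4.** *An irreducible, virtually abelian group generated by finitely many pseudo-reflections is finite or monomial.*

*Proof.* Assume $\dim V\ge2$, and take a normal abelian subgroup of finite index. If it is scalar, the generators have finite order. The determinant then has finite image, and the group is finite.

Otherwise the group permutes the isotypic components transitively, and some generator $R$ moves one of them. As $R-1$ is injective on that component, the components are lines. ∎

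**Lemma 2.5.** *Let $F$ be a nonzero rational function of bounded degree and let $m$ be large. Consider one of the equations $F(\lambda)=\lambda^m$ and $F(\lambda)^m=a\lambda$, with $a\neq0$. If its solutions in $\mathbb C^*$, with boundedly many exceptions, differ by roots of unity, then $F$ is a monomial $\theta\lambda^j$.*

*Proof.* Suppose not. Multiple solutions are zeros of $\lambda F'/F-m$, or of $m\lambda F'/F-1$, which is a nonzero function of bounded degree. So there are at least $m-O(1)$ distinct solutions.

After rescaling the two coordinates, the points $(\lambda,F(\lambda))$ become torsion points of the graph of $F$. By [BS], an irreducible curve in $(\mathbb C^*)^2$ that is not a translate of a subtorus has at most $22$ times the area of its Newton polygon many torsion points. This is a contradiction. ∎

## 3. Triples

### 3.1. The classification of Lisovyy and Tykhyy

For a $3\times3$ Cartan matrix, choose square roots of the $t_i$ and put
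$$X_{ij}=\frac{t_i+t_j+\kappa_{ij}}{\sqrt{t_i}\sqrt{t_j}},\qquad u=c_{12}c_{23}c_{31},\qquad u'=c_{13}c_{32}c_{21}.$$
The $X_{ij}$ are unchanged by convolution. A strongly connected matrix is determined up to gauge by the $t_i$, the $\kappa_{ij}$, $u$ and $u'$. Moreover, $u$ and $u'$ can be read from the other data and $\det C^\lambda$. We have
$$\begin{aligned}\kappa(R_1R_2R_1^{-1},R_3)&=\kappa_{23}-u+(u'-\kappa_{12}\kappa_{13})/t_1,\\ \kappa(R_2^{-1}R_1R_2,R_3)&=\kappa_{13}-u+(u'-\kappa_{12}\kappa_{23})/t_2.\end{aligned}\tag{2}$$
Let $X'_{23}$ and $X'_{13}$ be the corresponding values of $X$.

**Proposition 3.1.** *There are a finite set $\mathcal F=-\mathcal F$ containing $2$ and a nonzero polynomial $\Phi$ such that every strongly connected $3\times3$ Cartan matrix with finite orbit has one of the following types.*

- **(J)** *Some $C^\lambda$ has rank one.*
- **(D)** *Some $C^\lambda$ is gauge equivalent to $(2\cos\pi(a_i-a_j))$, with $a_i\in\mathbb Q$.*
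- **(E)** *The orbit has bounded size, and at least two of the $X_{ij}$ lie in $\mathcal F$. If all three do, then $\Phi(t_1/t_3,t_2/t_3)=0$.*

*In all cases, if $X_{23}'-X_{23}$ and $X'_{13}-X_{13}$ are nonzero, then their ratio is real.*

*Proof.* Choose $\lambda$ and $\xi\ne0$ with $C^\lambda\xi=0$. On $\mathbb C^3/\mathbb C\xi$ we get matrices $M_i=R_i^\lambda/\sqrt{\lambda t_i}\in SL_2(\mathbb C)$ with $\operatorname{tr}M_iM_j=X_{ij}$. Let $\tau_1,\dots,\tau_4$ be the traces of $M_1,M_2,M_3,M_1M_2M_3$.

The point $(X,Y,Z)=(X_{23},X_{13},X_{12})$ lies on the cubic
$$XYZ+X^2+Y^2+Z^2=\omega_1X+\omega_2Y+\omega_3Z+4-\omega_4,$$
where $\omega_i=\tau_i\tau_4+\tau_j\tau_k$ for $\{i,j,k\}=\{1,2,3\}$, and $\omega_4=\sum\tau_i^2+\prod\tau_i$. Its orbit under the three Vieta involutions is finite, and $X'_{23},X'_{13}$ are the Vieta conjugates of $X,Y$.

By [LT, Theorem 1], up to permutations and changes of two signs, this orbit is one of the following:

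- a fixed point, which is a singular point of the cubic;
- $\{(s,0,0),(s',0,0)\}$;
- $\{(1,0,0),(1,s,0),(1,0,s)\}$;
- $\{(1,1,1),(s,1,1),(1,s,1),(1,1,s)\}$;
- a Cayley orbit, with $\omega=0$ and coordinates in $2\cos\pi\mathbb Q$;
- one of 45 exceptional orbits, all of which are real.

The last assertion can be read from this list.

At a singular point, the representation is reducible or one of the four matrices is scalar [CL]. If $C^\lambda$ has rank two, the representation is irreducible and the $M_i$ are not scalar. The product is then a scalar $\mu$ on the quotient, and $C^{1/\mu}$ has rank one by (1). So a fixed point has type J.

If $\omega=0$, the $\tau_i^2$ all equal $0$ or all equal $4$. Hence the $t_i$ are equal, and we normalise them to $-1$. Then $\kappa_{ij}=2-X_{ij}=4\cos^2\pi(a_i-a_j)$ with rational $a_i$. Formula (2) and the Vieta relation determine $u+u'$, and $uu'=\kappa_{12}\kappa_{13}\kappa_{23}$. Both agree with the values for the cosine matrix, where $u=u'$. This is type D.

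The other orbits have type E. Indeed, when all three coordinates lie in $\mathcal F$, the parameter $\omega$ lies on a fixed algebraic curve, and the map $\tau\mapsto\omega$ is finite [CL]. ∎

**Corollary 3.2.** *The following hold in every position.*

1. *$c_{ij}\ne0$ if and only if $c_{ji}\ne0$. We then call the two entries* linked.
2. *Suppose the product of two linked entries has a double eigenvalue $\mu$ on $\mathbb C^2$. Then they are inverse to each other on $V_{1/\mu}$.*
3. *A connected sub-tuple of type D can be braided to $(r,r,r')$ on $V_\lambda$. It generates a finite dihedral group.*

*Proof.* (1) Suppose not. Bring the pair to the front. After a move if necessary, $c_{21}=0\ne c_{12}$. By strong connectedness and Lemma 2.2, we may assume $u\ne0$, while $u'=0$.

By (2), the ratio in Proposition 3.1 is $\sqrt{t_1}/\sqrt{t_2}$, which is therefore real. The full twist on the pair multiplies $u$ by $t_1/t_2$, which is therefore a root of unity. So $t_1=t_2$, and the product of the pair is a Jordan block with eigenvector $v_1$. Lemma 2.1 gives $c_{31}=0$, a contradiction.

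(2) The product is a Jordan block. By Lemma 2.1, every other coroot kills its eigenvector, which thus lies in $\ker C^{1/\mu}$. So the two roots are proportional in $V_{1/\mu}$. Transposing and reversing the tuple gives the same for the coroots. The product has determinant $t_1t_2/\mu^2=1$, so it is trivial.

(3) Moves act on $(a_2-a_1,a_3-a_2)$ through the standard action of $SL_2(\mathbb Z)$. We may therefore assume $a_1=a_2$ and apply (2). ∎

### 3.2. Large dihedral groups

A *frame* is a family of rank one idempotents $\pi_a=e_a\otimes e_a^*$ of $V$ which are pairwise *orthogonal*, meaning $\pi_a\pi_b=\pi_b\pi_a=0$. Its indices are called *sheets*. A *transposition* $(ab)$ is a pseudo-reflection with root $e_a-xe_b$ and coroot $e_a^*-x^{-1}e_b^*$, for some $x\in\mathbb C^*$.

If $R$ is a pseudo-reflection and $\pi$, $R^{-1}\pi R$ are orthogonal, then $R$ is a transposition of these two idempotents. If all entries permute a frame, then $G$ is monomial, by irreducibility.

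For $R=1-v\otimes\alpha$ with determinant $t$, put $p_a=\alpha(e_a)$ and $q_a=e_a^*(v)$. We say that $R$ *meets* $a$ if $(p_a,q_a)\neq(0,0)$.

**Proposition 3.3.** *If a sub-tuple of type D generates a dihedral group of large order $2N$, then the corresponding group $G_\lambda$ is monomial.*

*Proof.* Normalise $\lambda=1$.

*Step 1.* Let two entries be transpositions $(ab)$ whose product has order $N$, and let $R$ be a later entry. We claim that $R$ is a transposition $(ab)$ or meets at most one of $a,b$.

Braiding the pair produces $N$ transpositions $r_x$, and any two consecutive ones form a sub-tuple with $R$. If one of these triples has type D, then $R$ is a transposition $(ab)$ by Corollary 3.2(3).

Otherwise, at least half of the numbers
$$\kappa(r_x,R)=(p_a-xp_b)(q_a-x^{-1}q_b)$$
lie in a set of bounded size. This is clear in type E. In type J we have $\lambda\kappa=(1+\lambda)(1-\lambda t)$, where $\lambda$ is one of two numbers determined by the pair. So this function of $x$ is constant, and $p_aq_b=p_bq_a=0$. Corollary 3.2(1) now gives the claim.

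*Step 2.* Choose a position $(r,r,T_1,\dots,T_{d-1},\dots)$ and a frame of $d$ sheets with the following properties, with $d$ maximal.

- The $T_i$ are transpositions forming a tree on the sheets, so they generate $\mathfrak S_d$.
- The entry $r$ is a transposition, and its product with the element of $\mathfrak S_d$ exchanging the same sheets has order $N$.

Corollary 3.2(3) provides such a position with $d=2$.

Fix sheets $a\ne b$. We can conjugate the block $(r,r)$ by $\mathfrak S_d$ onto these sheets, and braid the tree so that it starts with $(ab)$. One more move gives three transpositions $(ab)$, the first two having a product of order $N$. By Step 1, a later entry $R$ is a transposition of two sheets or meets at most one sheet.

Suppose $R$ meets only $a$, and let $r''$ be the third transposition above. Step 1 applies to $R^{-1}r''R$, which meets $b$. If it is a transposition $(ab)$, then $R$ commutes with $\pi_a$. Otherwise it does not meet $a$, so $R^{-1}\pi_aR$ is orthogonal to the whole frame. Then $R$ extends the tree, contrary to maximality. Hence all entries permute the frame. ∎

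We call the tuple *narrow* if Proposition 3.3 does not apply to it. After enlarging $\mathcal F$ and $\Phi$, **every connected sub-tuple of length three of a narrow tuple has type J or E**.

## 4. Proof of Theorem A

### 4.1. Monomial tuples

We use the following theorem of Kluitmann [Kl]. The factorisations of a given permutation into a given number of transpositions generating $\mathfrak S_d$ form a single braid orbit.

**Proposition 4.1.** *If some $G_\lambda$ is virtually abelian, the tuple is standard.*

*Proof.* By Lemma 2.4, we may assume that $G$ is infinite and monomial of rank $d$. Each entry is a transposition or is diagonal. So the local system is $\varphi_*\chi$ as in Definition 1.2, for a covering $\varphi$ by a curve of some genus. Suppose this genus is positive, so that $d\ge2$.

The $d$ lines are the common eigenlines of all small enough subgroups of finite index in $G$. Indeed, such subgroups are not scalar, and $\mathfrak S_d$ is primitive. The orbit is therefore finite up to *monomial* conjugacy. So is its image in $A\wr\mathfrak S_d$, where $A$ is $\mathbb C^*$ modulo torsion. We work in this group.

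As the genus is positive, Kluitmann's theorem gives a position $(r_1,r_2,r_3,\dots)$ in which $r_1,r_2,r_3$ lie over the same transposition and the entries from $r_3$ on generate a transitive group. The centraliser of that group is finite modulo scalars. So moves fixing those entries produce only finitely many pairs $(r_1,r_2)$.

Twisting the pair forces $r_1=r_2$, since $A$ is torsion-free. The same argument applied to $(r_3,r_1,r_1,\dots)$ gives $r_3=r_1$. Conjugating the block $(r_1,r_1)$ now shows that $r_1$ has a finite conjugacy class in the image of $G$.

Every diagonal element of this image is therefore scalar. In particular, the diagonal entries are trivial. All determinants are then trivial in $A$, and so are all diagonal elements. Thus the finitely generated group $G$ is finite, a contradiction. ∎

It remains to show that a narrow tuple of large length has a virtually abelian $G_\lambda$.

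### 4.2. Finding a regular sub-tuple

**Lemma 4.2.** *After a number of moves bounded in terms of $n$, the first entry is linked to all the others.*

*Proof.* If this fails, some $R_j$ not linked to $R_1$ is linked to an $R_i$ that is. Bring $R_j$ next to $R_i$, conjugating the entries it crosses. This preserves their links to $R_1$, because $R_j$ commutes with $R_1$. Then conjugate $R_j$ by $R_i^{\pm1}$, which links it to $R_1$. Repeat. ∎

A *rank one block* is a sub-tuple whose Cartan matrix has rank one and no zero entry. A *tree* of size $k$ is a sub-tuple with the Cartan matrix of $k$ transpositions generating $\mathfrak S_{k+1}$.

**Proposition 4.3.** *Given $m$, a narrow tuple of sufficiently large length has, after convolution, a rank one block or a tree of size $m$.*

*Proof.* We pass repeatedly to long subsequences by Ramsey's theorem.

*Step 1: pairwise linked entries.* By Lemma 4.2, there is an entry $R_0$ followed by many entries $R_1,R_2,\dots$ linked to it. We may assume that these are pairwise linked or pairwise unlinked.

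In the second case, assume further that all $\kappa_{0l}/t_l$ lie in an open half-plane bounded by a line through $0$. Move $R_0$ to the right. At an odd entry, conjugate that entry, and at an even entry, conjugate the moving one. For odd $i<j$, the new Cartan entry is
$$-\frac{c_{i0}c_{0j}}{t_0}\sum_{i<l<j,\ l\text{ even}}\frac{\kappa_{0l}}{t_l}\ne0 .$$
In both cases we get a long sub-tuple of pairwise linked entries. We may assume that all its triples have the same type.

*Step 2: type J.* The triple $(1,k,l)$ has rank one at a common root $\lambda_{kl}$ of $D_{\{1,k\}}$ and $D_{\{1,l\}}$. Number the two roots of each $D_{\{1,k\}}$, and colour the pair $k<l$ by the two numbers of $\lambda_{kl}$. On a monochromatic subsequence, $\lambda_{kl}$ depends only on $k$ and also only on $l$. It is thus a constant $\lambda$ once the endpoints are removed. Then $c^\lambda_{kl}c^\lambda_{11}=c^\lambda_{k1}c^\lambda_{1l}$ for all $k,l$, and we have a rank one block.

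*Step 3: type E.* We may assume that all $X_{ij}$ equal one element of $\mathcal F$. The nonzero polynomial $\Phi$ cannot vanish on all increasing triples from a long sequence of distinct $t_i$. So we may assume the $t_i$ are equal, and normalise them to $-1$. Then $X=2-\kappa$ for every pair, and we may assume $\kappa_{ij}=\kappa$ is constant.

Put $u_{ijk}=c_{ij}c_{jk}c_{ki}$ and $\kappa'_{ijk}=\kappa+\kappa^2-u_{ijk}-\kappa^3/u_{ijk}$. For $i<j<k<l$, the three pairs of the sub-tuple $(R_i,R_jR_kR_j,R_l)$ have invariants $\kappa'_{ijk}$, $\kappa'_{jkl}$ and $\kappa$.

If both $2-\kappa'_{ijk}$ and $2-\kappa'_{jkl}$ were outside $\mathcal F$, this triple would have type J. Its three invariants would then be equal, which is absurd. So we may assume that $u_{ijk}$ is constant. In a suitable gauge, $c_{ij}=x$ and $c_{ji}=y$ for all $i<j$, with $xy\neq0$.

Put $A=1+(1-y)\lambda$ and $B=1-x+\lambda$. For the first $L$ entries,
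$$D_{\{1,\dots,L\}}(\lambda)=\frac{xA^L-\lambda yB^L}{x-\lambda y}.$$
If $A$ and $B$ have a common root, we get a rank one block at that root. Otherwise, every solution $\lambda\ne x/y$ of $(A/B)^L=\lambda y/x$ is a root of this determinant and not of the next one. Lemmas 2.1 and 2.5 show that $A/B$ is a non-constant monomial. Hence $x=y=1$, which is the Cartan matrix of the tree $(01),(02),\dots$ ∎

### 4.3. First case: a large rank one block

**Lemma 4.4.** *The entries of a rank one block of size at least $7$ have the form $R(t_i)=1+(t_i-1)\pi$ on $V$, for one rank one idempotent $\pi$, their* axis.

*Proof.* Cousin and Moussard [CM] prove the following. Consider a representation into $\mathrm{Aff}(\mathbb C)$ of the fundamental group of a sphere with at least seven punctures, with non-trivial linear part at every puncture. If its braid orbit is finite, it has a fixed point.

Any two entries of the block lie in a sub-block $I$ of size $6$ or $7$ with $\prod_It_i\ne1$. Choose the gauge $c_{ij}=1-t_j$, so that the coroots of $I$ have a common restriction $\alpha$ to $\mathbb C^I$. Let $\beta$ be the restriction of any other coroot. Then
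$$\alpha R_i=t_i\alpha,\qquad\beta R_i=\beta-\beta(v_i)\alpha .$$
If $\beta\notin\mathbb C\alpha$, this is an affine representation with finite orbit and no fixed point, which is impossible. So the roots of $I$ are proportional in $V$. By duality, so are the coroots. ∎

Fix a large $M$, and suppose we have a much larger block with axis $\pi_0$.

Suppose first that some value $t$ of order at most $M$ occurs more than $M$ times. Then some copies of $R(t)$ have product $1$, and a further copy is among the remaining entries. Lemma 2.3, applied to all the remaining entries, shows that $G$ is virtually abelian.

Otherwise we may assume that every $t_i$ in the block has order greater than $M$, possibly infinite. Among any $M^2$ of them, there are $M$ distinct values or $M$ equal ones. So their sub-products take at least $M$ values different from $1$. Call a rank one block *good* if it consists of $2M^2$ such entries.

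**Lemma 4.5.** *The axes $\pi,\pi'$ of two disjoint good blocks, one after the other in a position, are equal or orthogonal.*

*Proof.* If the blocks are not linked, the axes are orthogonal. Otherwise $\rho=\operatorname{tr}\pi\pi'\ne0$.

Replacing consecutive entries by their product preserves finiteness of the orbit. So we obtain triples $(R(t),R(t'),R'(t''))$ with finite orbit, where $t$ and $t'$ each range over $M$ values and $R'(t'')$ is an entry of the second block. Here
$$X_{13}^2=\frac{\bigl(t+t''+(1-t)(1-t'')\rho\bigr)^2}{tt''},$$
which is not constant in $t$, because $t''\ne-1$. The same holds for $X_{23}$ and $t'$.

Choose $t\ne t''$ and $t'$ with $X_{13},X_{23}\notin\mathcal F$. By Proposition 3.1, the triple has rank one at some $\lambda$. The minor on rows $1,2$ and columns $2,3$ forces $\lambda=1$, and hence $\rho=1$. The two blocks together form a rank one block, and Lemma 4.4 gives $\pi=\pi'$. ∎

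Choose a position $(B,B',T_1,\dots,T_h,\dots)$ with the following properties, with $h\ge0$ maximal. The blocks $B,B'$ are good with axis $\pi_0$, and $\pi_0$ together with the $\pi_i=T_i^{-1}\pi_0T_i$ is a frame. Each $T_i$ is then a transposition $(0i)$. Let $R$ be a later entry, brought just after $T_h$.

Given $0\le i,j\le h$, move $B'$ to the right past $R$. Conjugate it by $T_i$ (if $i>0$) and by $R$, and conjugate the other $T_l$ by its product. Its axis becomes $R^{-1}\pi_iR$, and each $T_l$ remains a transposition $(0l)$. In the same way, move $B$ to the axis $\pi_j$. By Lemma 4.5, $R^{-1}\pi_iR$ is equal or orthogonal to $\pi_j$.

Suppose $R^{-1}\pi_iR$ is orthogonal to the whole frame. Then $R$ is a transposition between $i$ and a new sheet. If $i=0$, it contradicts the maximality of $h$. If $i>0$, it commutes with the $T_l$ for $l\ne i$, so we can move it left and conjugate it by $T_i$, with the same contradiction.

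Hence all entries permute the frame, and $G$ is monomial.

### 4.4. Second case: a large tree

Consider a tree of size $k$, with sheets $0,\dots,k$ and roots $e_a-e_b$. Its product is a $(k+1)$-cycle $c$. By Kluitmann's theorem, for every sheet $a$ it can be braided into the *star*
$$(a\,a_1),\dots,(a\,a_k),\qquad a_j=c^{-j}(a).$$
If $a\in A$, the entries with $a_j\in A$ multiply to the cycle induced by $c$ on $A$.

Let $R=1-v\otimes\alpha$ be a later entry, with determinant $t$. Define $p_a,q_a$, up to additive constants, by
$$\alpha(e_a-e_b)=p_a-p_b,\qquad(e_a^*-e_b^*)(v)=q_a-q_b.$$
By Corollary 3.2(1), $p_a=p_b$ if and only if $q_a=q_b$.

**Lemma 4.6.** *If $k$ is large, we can normalise so that $(p_a,q_a)=(0,0)$ except on at most two* special *sheets. Moreover:*

- *if there is one special sheet $a$, then either $p_aq_a=1-t$, or $t=-1$ and $p_aq_a=1$;*
- *if there are two special sheets $a,b$, then $t=-1$ and $p_aq_a=p_bq_b=1$.*

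*Proof.* *Step 1: many sheets have the same value.* Put $\kappa^{ab}=(p_a-p_b)(q_a-q_b)$. The entries $(ab)$, $(ac')$ and $R$ form a sub-tuple for any three sheets $a,b,c'$.

Let $\mathcal K$ consist of $0$, the values of $\kappa^{ab}$ with $X\in\mathcal F$, and the two values possible in type J. This set has bounded size. If $\kappa^{ab}\notin\mathcal K$, narrowness gives $\kappa^{ac'},\kappa^{bc'}\in\mathcal K$ for every other sheet $c'$.

So, unless $p$ is constant, there are $a,b$ with $\kappa^{ab}\ne0$ such that $\kappa^{ac'}$ and $\kappa^{bc'}$ always lie in $\mathcal K$. These two numbers leave at most two possibilities for $(p_{c'},q_{c'})$.

Hence $(p,q)$ is constant on a large set of sheets. Normalise this value to $(0,0)$, and call special the sheets with another value. For them, $m_a=p_aq_a\ne0$.

*Step 2: an identity.* Choose $h\in\{1,2,3\}$ special sheets. One of the gaps between them, in the cyclic order, contains many non-special sheets. Let $A$ consist of the $h$ chosen sheets and of all these non-special sheets but one. Put $L=|A|$, and number the chosen sheets $1,\dots,h$ consecutively along the induced cycle $c_A$.

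Let $I$ be a star on $A$ followed by $R$. Choosing the centre next to the omitted sheet, we may have $I$ preceded by a transposition $W$ that adds this sheet to the gap.

Put $\delta=1-t-\sum_{a\le h}m_a$. On $\mathbb C^A\oplus\mathbb Cv$, the vector $v-\sum_{a\le h}q_ae_a$ is fixed by $c_A$, and $\alpha$ takes the value $\delta$ on it. The formula for the determinant of a rank one perturbation gives
$$(1-\lambda)D_I=\det(1-\lambda c_AR)=P-\lambda^LQ,$$
where
$$P=1-\lambda+\delta\lambda+(1-\lambda)\sum_{a<b}p_bq_a\lambda^{b-a},\qquad Q=1-\lambda+\delta\lambda-(1-\lambda)\sum_{a\ge b}p_bq_a\lambda^{b-a}.$$
For $I\cup\{W\}$, the same formula holds with $L+1$ in place of $L$. Lemmas 2.1 and 2.5 show that **$P/Q$ is a monomial**.

*Step 3: consequences.* For $h=1$, we have $P=1-(t+m_1)\lambda$ and $Q=1-m_1-t\lambda$. Hence either $m_1=1-t$, or $m_1=1$ and $t=-1$.

For $h\ge2$, the extreme terms of $P$ are $1$ and $-p_hq_1\lambda^h$. Those of $Q$ are $-p_1q_h\lambda^{1-h}$ and $-t\lambda$. Also $P(1)=Q(1)=\delta$. Therefore
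$$P=\theta\lambda^{h-1}Q,\qquad\theta=-\frac1{p_1q_h},\qquad m_1m_h=-t,\qquad\delta(\theta-1)=0.\tag{3}$$

Take $h=2$. If $t=-1$, then $m_1,m_2\in\{1,2\}$, so both equal $1$.

Suppose $t\ne-1$. Then $m_1=m_2=1-t$ and $(1-t)^2=-t$, so $t$ is a primitive sixth root of unity. As $\delta=t-1\ne0$, (3) gives $p_1q_2=-1$ and $p_2q_1=t$. Thus $\kappa^{12}=3(1-t)$, and the product $(12)R$ has the double eigenvalue $1-t=1/t$. By Corollary 3.2(2), this product is trivial on $V_t$.

In the star centred at one of the two sheets, six transpositions precede $(12)$. Lemma 2.3, applied at $\lambda=t$, shows that they define a virtually abelian irreducible group. It has rank $6$, since $1+t+\dots+t^6\ne0$, and its generators have order $3$. It is not monomial, because transpositions have order $2$. It is not finite and primitive either, since finite primitive reflection groups of rank at least $5$ contain only reflections of order $2$ [ST]. This contradicts Lemma 2.4.

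Finally take $h=3$. Then $t=-1$, all $m_a=1$, and $\delta=-1$. By (3), $\theta=1$, so $p_3=-p_1$ and $q_3=-q_1$. Moreover,
$$(\lambda^2-1)Q=P-Q=(1-\lambda)\Bigl(\sum p_b\lambda^b\Bigr)\Bigl(\sum q_a\lambda^{-a}\Bigr).$$
At $\lambda=-1$ this gives $p_2q_2=0$, a contradiction. ∎

Now take a tree of maximal size $k$ and place it first. A later entry cannot have a single special sheet with $t=-1$ and $p_aq_a=1$, because it would extend the tree. So every later entry with a special sheet satisfies $1-t=\sum p_aq_a$. Its Cartan data with the tree are those of a diagonal pseudo-reflection or of a transposition of $\mathbb C^{k+1}$.

Write $V=V'\oplus V''$, where $V'$ is spanned by the roots of the tree and $V''$ is fixed by the tree. Embed $V'$ as the sum-zero hyperplane of $\mathbb C^{k+1}$, and put $V^+=\mathbb C^{k+1}\oplus V''$. Extend the coroots of the tree by $e_a^*-e_b^*$, and every later coroot by $\alpha(e_a)=p_a$. All entries now act on $V^+$.

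For an entry $R$ with a special sheet, put $f=v-\sum q_ae_a$. This vector is fixed by the tree and by $R$.

**Lemma 4.7.** *The vector $f$ is fixed by every entry.*

*Proof.* Let $R'$ be another later entry, with coroot $\alpha'$. We may assume it comes after $R$. Indeed, conjugating it by $R$ changes neither $\alpha'(f)$ nor the vanishing of $\alpha'$ on most sheets.

Centre the star at a special sheet $a$ of $R$, chosen so that its last five entries $(ax)$ involve no other special sheet of $R$. Move $R$ to the left across these five entries, conjugating them. We have
$$R^{-1}e_a=\theta e_b+\theta'f,\qquad\theta\theta'\ne0,$$
where $b$ is the other special sheet if there is one, and $b=a$ otherwise. The five new roots are $\theta(e_b-e'_x)$, with $e_x'=\theta^{-1}(e_x-\theta'f)$.

The Cartan matrix of the tree and $R$ is that of monomial matrices. So these five entries and the unchanged ones again form a tree of size $k$, in which $e'_x$ replaces $e_x$.

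At least three of the five sheets $x$ are not special for $R'$, and for them $\alpha'(e'_x)=-\theta^{-1}\theta'\alpha'(f)$. On most other sheets, $\alpha'$ still vanishes. Lemma 4.6, applied to the new tree, gives $\alpha'(f)=0$. ∎

Let $\Lambda\subset V^+$ be the space of vectors fixed by all entries. Modulo $\Lambda$, every entry acts on the $e_a$ by a monomial matrix. So the image of $\mathbb C^{k+1}$ in $V^+/\Lambda$ is a quotient of a monomial representation.

The irreducible space $V$ embeds in $V^+/\Lambda$ and meets this image in at least $V'$. It is therefore contained in the image, and $G$ is virtually abelian.

Together with Propositions 3.3, 4.1 and 4.3, this proves Theorem A. ∎

## 5. Proof of Theorem B

By Theorem A and Propositions 3.3 and 4.1, it suffices to bound the orbit of a narrow tuple in terms of $n$. In this section, "bounded" means bounded in terms of $n$.

Triples of type J or E have orbits of bounded size. So a single integer $N$ works in Lemma 2.1 for every pair and every third entry linked to it.

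We first show that $\kappa_{12}$ takes boundedly many values over all positions. We may assume that $R_1,R_2$ are linked. Let $\mu_1,\mu_2$ be the eigenvalues of $g=R_1R_2$ on $\mathbb C^2$, so that $\mu_1\mu_2=t_1t_2$ and $\mu_1+\mu_2=t_1+t_2+\kappa_{12}$.

### 5.1. First case: $\mu_1^N=\mu_2^N$

The $t_i$ are only permuted by moves. The two relations above then leave boundedly many values for $\kappa_{12}$.

### 5.2. Second case: $\mu_1^N\ne\mu_2^N$

Let $\xi_1,\xi_2\in\mathbb C^2$ be the eigenvectors. By Lemma 2.1, each entry $j\ge3$ linked to the pair has a *colour* $b\in\{1,2\}$. This means that $gv_j-v_j$ is a nonzero multiple of $\xi_b$, that $\alpha_j(\xi_b)\neq0$, and that $\alpha_j(\xi_{3-b})=0$.

No connected component of $\{3,\dots,n\}$ contains both colours. Otherwise Lemma 2.2 would produce an entry such that $gv_j-v_j$ has a nonzero $\xi_1$-coordinate and $\alpha_j(\xi_2)\ne0$.

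Let $S$ be the union of the components containing colour $1$. The subspace of $\mathbb C^n$ spanned by $\xi_1$ and the $v_j$, $j\in S$, is invariant under $g,R_3,\dots,R_n$. On it, the total product has determinant $\mu_1\prod_{j\in S}t_j$.

This determinant is a product of eigenvalues of the total product, and these eigenvalues are braid invariants. So $\mu_1$, and hence $\kappa_{12}$, takes boundedly many values.

### 5.3. Conclusion

Any pair can be brought to the front, so all the $\kappa_{ij}$ take boundedly many values. By Lemma 4.2, every position is a bounded number of moves away from one in which $R_1$ is linked to all other entries.

The Cartan matrix of such a position is determined up to gauge by the $t_i$, the $\kappa_{ij}$, and the numbers $u,u'$ of the triples $(1,i,j)$. These numbers take boundedly many values, by (2) and the relation $uu'=\kappa_{1i}\kappa_{ij}\kappa_{1j}$. The orbit is therefore bounded. ∎

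## References

[BS] F. Beukers, C. Smyth, *Cyclotomic points on curves*, in Number Theory for the Millennium I (2002), 67–85.

[Bo] P. Boalch, *From Klein to Painlevé via Fourier, Laplace and Jimbo*, Proc. London Math. Soc. 90 (2005).

[BLM] S. Bronstein, T. Le Fils, A. Maret, *Pure mapping class group fixed points in PU(2,1)*, arXiv:2611.09874.

[BM] S. Bronstein, A. Maret, *Tykhyy's conjecture on finite mapping class group orbits*, arXiv:2409.04379.

[CGSS] P. Cameron, J.-M. Goethals, J. Seidel, E. Shult, *Line graphs, root systems, and elliptic geometry*, J. Algebra 43 (1976).

[CL] S. Cantat, F. Loray, *Dynamics on character varieties and Malgrange irreducibility of Painlevé VI equation*, Ann. Inst. Fourier 59 (2009).

[Co] G. Cousin, *Algebraic isomonodromic deformations of logarithmic connections on the Riemann sphere and finite braid group orbits on character varieties*, Math. Ann. 367 (2017).

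[CM] G. Cousin, D. Moussard, *Finite braid group orbits in Aff(C)-character varieties of the punctured sphere*, Int. Math. Res. Not. (2018).

[DR] M. Dettweiler, S. Reiter, *An algorithm of Katz and its application to the inverse Galois problem*, J. Symbolic Comput. 30 (2000).

[DM] B. Dubrovin, M. Mazzocco, *Monodromy of certain Painlevé-VI transcendents and reflection groups*, Invent. Math. 141 (2000).

[FV] M. Fried, H. Völklein, *The inverse Galois problem and rational points on moduli spaces*, Math. Ann. 290 (1991).

[Gi] A. Girand, *A new two-parameter family of isomonodromic deformations over the five punctured sphere*, Bull. Soc. Math. France 144 (2016), 339–368.

[Kl] P. Kluitmann, *Hurwitz action and finite quotients of braid groups*, Contemp. Math. 78 (1988).

[LLL] Y. H. J. Lam, A. Landesman, D. Litt, *Finite braid group orbits on SL₂-character varieties*, arXiv:2308.01376.

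[LT] O. Lisovyy, Y. Tykhyy, *Algebraic solutions of the sixth Painlevé equation*, J. Geom. Phys. 85 (2014).

[Mi] J. Michel, *Hurwitz action on tuples of Euclidean reflections*, J. Algebra 295 (2006).

[Ne] H. Negami, *Finite images of braid group representations and algebraic solutions of KZ-type equations*, arXiv:2609.25805.

[ST] G. C. Shephard, J. A. Todd, *Finite unitary reflection groups*, Canad. J. Math. 6 (1954).

[Ty] Y. Tykhyy, *Finite orbits of monodromies of rank two Fuchsian systems*, 2022.
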